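\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\K}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The classification of complete Riemannian metrics of cohomogeneity one
with $Spin(7)$-holonomy.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all complete simply connected $8$-manifolds with holonomy contained in
$Spin(7)$ on which $SU(3)$ acts with cohomogeneity one. No ansatz for the metric
is assumed. The explicit metrics of Bazaikin and Malkovich and the hyperk\"ahler
Calabi metric are the only ones whose holonomy is smaller than $Spin(7)$. We also
find all complete simply connected manifolds with holonomy $Spin(7)$ which have
cohomogeneity one under an arbitrary compact group.
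\end{abstract}

\sloppy

\section{Introduction.}

The earliest complete metrics with holonomy $SU(4)$, $Sp(2)$ and $Spin(7)$ were
constructed by Calabi \cite{Calabi} and by Bryant and Salamon \cite{BS}. Their
basic examples have cohomogeneity one, that is, a compact group of isometries has
orbits of codimension one. Many more metrics of this kind have been found since,
each within some ansatz. Here we drop the ansatz and prove that, for the group
$SU(3)$ or for full holonomy, the known metrics exhaust the simply connected case.

More precisely, let $\eta_1,\dots,\eta_7$ be a co-frame adapted to the
$3$-Sasakian structure of the Aloff--Wallach space $N_{1,1}$. Bazaikin and
Malkovich \cite{BM} studied the metrics
\[
dt^2+A_1^2\eta_1^2+A_2^2\eta_2^2+A_3^2\eta_3^2
+B^2(\eta_4^2+\eta_5^2)+C^2(\eta_6^2+\eta_7^2),\tag{$*$}
\]
whose coefficients depend on $t$, and obtained the family
\[
\bar g_\alpha=\frac{r^2dr^2}{h}+h\,\eta_1^2+r^2(\eta_2^2+\eta_3^2)
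+(r^2+\alpha^2)(\eta_4^2+\eta_5^2)+(r^2-\alpha^2)(\eta_6^2+\eta_7^2),\tag{$**$}
\]
where $r\ge1$ and $h=(r^8-2\alpha^4(r^4-1)-1)/(r^2(r^4-\alpha^4))$; see also
\cite{KY2}. For $0\le\alpha<1$ this is a complete metric with holonomy $SU(4)$ on
the canonical bundle $\K_F$ of the flag manifold $F=SU(3)/T^2$. The metric
$\bar g_1$ is the hyperk\"ahler Calabi metric on $T^*\C P^2$. They also classified
the complete metrics $(*)$ on $\K_F$ for which a certain $Spin(7)$-structure is
parallel. A general $SU(3)$-invariant metric on $N_{1,1}$, however, has ten
coefficients, and $SU(3)$ has other orbits. Put
\[
E_j=SU(3)\times_{U(2)}(\C^2\otimes{\det}^j),\quad j\ge0,\qquad
W=SU(3)\times_{SU(2)}\R^3 .
\]
In particular $E_1=T^*\C P^2$. In section 3 we describe a one-parameter family of
metrics $g_q$ near the zero section of each of these bundles. As usual, AC stands
for asymptotically conical, and ALC for asymptotically locally conical (one circle
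keeps a finite length at infinity).

\medskip
{\bf Theorem 1.} {\it Let $X$ be a complete simply connected Riemannian
$8$-manifold with holonomy contained in $Spin(7)$, on which $SU(3)$ acts
isometrically with cohomogeneity one. Then $X$ is homothetic to one of the
following spaces:

1) $\K_F$ with a metric $\bar g_\alpha$, $0\le\alpha<1$;

2) $\K_F$ with one of the ALC-metrics of \cite{Baz1};

3) $W$ or $E_j$ with a metric $g_q$, $q\ge q_*$, where the number $q_*$ depends on
the bundle. The metric $g_{q_*}$ is AC, and $g_q$ is ALC for $q>q_*$. On $E_1$ the
metric $g_{q_*}$ is $\bar g_1$.

All these metrics are smooth and complete. Their holonomy equals $Spin(7)$, with
the exception of $\bar g_\alpha$, $0\le\alpha\le1$.}

\medskip
Thus $(**)$ is the full list of such metrics with reduced holonomy. For full
holonomy the assumption on the group can be removed too.

\medskip
{\bf Theorem 2.} {\it The complete simply connected Riemannian $8$-manifolds with
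holonomy $Spin(7)$ which admit an isometric cohomogeneity one action of a compact
Lie group are, up to homothety, exactly the following:

1) the spaces of Theorem 1, other than $\bar g_\alpha$, $0\le\alpha\le1$;

2) the canonical bundle $\K_{\C P^3}$ with one of the ALC-metrics of \cite{Baz1};

3) the spinor bundle $\cS$ over $S^4$ with a metric $g_q$, $q\ge q_*$, where
$g_{q_*}$ is the Bryant--Salamon metric;

4) $\R^8$ with the metric $\mathbb A_8$ of \cite{CGLP1}.}

\medskip
The metrics in these lists are not new; the point is that there are no others.
Those on $\R^8$ and $\cS$ go back to \cite{BS,CGLP1}. Those on the canonical bundles
were found numerically in \cite{CGLP2,KY2} and constructed in \cite{Baz1}. The
solutions $(*)$ with $B=C$ were analysed in \cite{Baz1,Baz2}. Reidegeld \cite{R1}
determined the singular orbits and the diagonal local solutions for $SU(3)$.
Lehmann \cite{Leh} established the transition from ALC to AC on $W$ and $E_0$. On
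the other $E_j$, Chi \cite{Chi1,Chi2} constructed an interval of ALC-metrics ending
in an AC-metric; we show that no other parameter gives a complete metric. For
$G_2$-metrics with a simple symmetry group, a classification is given in \cite{CS}.

In section 2 we reduce the equations on $N_{1,1}$, without diagonalizing, to a
system for one symmetric matrix and one vector. In section 3 we treat the solutions
with an extra circle symmetry by turning their equations into an order-preserving
gradient system. The idea of locating an AC-metric by comparing solutions comes
from \cite{FHN,Leh}. In section 4 we show that completeness forces the solutions of
section 2 to be diagonal or to give the Calabi metric. The instability behind this
was observed, for diagonal ALC ends, in \cite{KY2}. Theorem 2 is proved in
section 5.

\section{Description of the spaces and of the invariant $Spin(7)$-structures.}

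Let $X$ be a complete simply connected non-flat manifold with a parallel
$Spin(7)$-form $\Phi$. Let a compact connected group $G$ act on $X$ almost
effectively, with cohomogeneity one, preserving $\Phi$. An isometric action
preserves $\Phi$ automatically if the holonomy is $Spin(7)$. It also does so if $G$
is $SU(3)$ or $Sp(2)$: the parallel spinors of one chirality form a space of
dimension at most $4$ \cite{Wang}, on which these groups can only act trivially.
The flat $\R^8$ has no $SU(3)$-action of cohomogeneity one, so it plays no role.

The manifold $X$ has no Euclidean factor, because the complementary factor would be
compact, homogeneous and Ricci-flat. By the theorems of Bochner and
Cheeger--Gromoll, $X$ is non-compact and has one end. Hence $X=G\times_K\R^n$, where
$K$ is connected, $n\ge2$, and the principal isotropy group $H$ satisfies
$K/H=S^{n-1}$. We denote by $t$ the distance from $G/K$ and lift all structures to
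$\R_+\times M$, where $M=G/H^0$. Write $\Phi=dt\wedge\varphi+\psi$. Then $\Phi$ is
parallel if and only if $d\psi=0$ and $\partial_t\psi=d\varphi$ on $M$.

\medskip
{\bf Lemma 1.} {\it If $G=SU(3)$, then $X$ is $\K_F$, $W$ or $E_j$, and
$M=N_{1,1}$ only for $\K_F$ and $E_1$. If $G=Sp(2)$ and $M=S^7$, then $X$ is
$\K_{\C P^3}$, $\cS$ or $\R^8$.}

\medskip
{\bf Proof.} For $SU(3)$ we have $\dim K=n$, so $K$ is $T^2$, $SU(2)$, $SO(3)$ or
$U(2)$. For $SO(3)$ the tangent space is a sum of irreducible modules
$\R^3\oplus\R^5$. This is impossible, since the triple cross product of a basis of
$\R^3$ would be a fixed vector. The group $SU(2)$ gives $W$. The group $U(2)$ gives
the bundles $E_j$, $j\in\mathbb Z$, where $E_j\cong E_{-1-j}$ and $H$ has weights
$(1,j,-1-j)$. For $Sp(2)$, the group $K$ is $Sp(1)\times U(1)$, $Sp(1)^2$ or $Sp(2)$,
and the last two give $\cS$ and $\R^8$.

It remains to find the slice when $n=2$. The weights
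$\pm\gamma_1,\dots,\pm\gamma_4$ of a torus in $Spin(7)$ satisfy a relation
$\pm\gamma_1\pm\dots\pm\gamma_4=0$. So the weight of the slice is a non-zero signed
sum of the three isotropy weights of $G/K$. For $F$ it is twice a root. For $\C P^3$
it must also vanish on $Sp(1)$. In both cases we get the canonical bundle.
\hfill$\Box$

\medskip
In the rest of this section $M$ is $N_{1,1}$ or $S^7$. As in \cite{BM}, put
\[
\omega_1=2(\eta_{45}-\eta_{67}),\ \ \omega_2=2(\eta_{46}-\eta_{75}),\ \
\omega_3=2(\eta_{47}-\eta_{56}),\ \ \omega_0=2(\eta_{45}+\eta_{67}).
\]
These span the invariant horizontal $2$-forms; on $S^7$ the form $\omega_0$ is
absent. For a cyclic permutation $(a,b,c)$ of $(1,2,3)$ put
$\hat\eta_a=\eta_b\wedge\eta_c$. Then
\[
d\eta_a=\omega_a-2\hat\eta_a,\qquad
d\omega_a=2\,d\hat\eta_a=2(\omega_b\wedge\eta_c-\eta_b\wedge\omega_c),\qquad d\omega_0=0.
\]
The normalizer of $H^0$ rotates $(\eta_a)$ and $\omega=(\omega_a)$ simultaneously by
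an arbitrary element of $SO(3)$.

The fixed space of $H^0$ in a tangent space of $X$ is a Cayley plane. It is spanned
by $\partial_t$ and the vertical directions. Therefore every invariant
$Spin(7)$-form is
\[
\Phi=e^{0123}-\tfrac12\Omega_1^2+(e^{01}-e^{23})\wedge\Omega_1
+(e^{02}-e^{31})\wedge\Omega_2+(e^{03}-e^{12})\wedge\Omega_3 ,
\]
where $e^0=dt$, $e^i=\sum_aA_{ia}\eta_a$ and
$\Omega_i=\sqrt\mu\,(L\omega+\ell\omega_0)_i$. Here $\mu>0$, $D=\det A\ne0$,
$LL^T-\ell\ell^T=I$ and $\det L>0$. The last two conditions say that the $\Omega_i$
form a quaternionic triple oriented like the $\omega_i$. On $S^7$ we have $\ell=0$.
Put
\[
P=-\sqrt\mu\,DA^{-1}L,\quad v=-\sqrt\mu\,DA^{-1}\ell,\quad
Q=PP^T-vv^T=\mu D^2(A^TA)^{-1}.
\]
Then $\det P<0$ and
\begin{equation}\label{forms}
\begin{aligned}
\psi&=4\mu\,\eta_{4567}+\sum\nolimits_a\hat\eta_a\wedge(P\omega+v\omega_0)_a,\\
\varphi&=D\eta_{123}-\mu D\sum\nolimits_a\eta_a\wedge(Q^{-1}P\omega+Q^{-1}v\,\omega_0)_a .
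\end{aligned}
\end{equation}
The metric is determined by $\mu$, $Q$ and $u=P^{-1}v$. Indeed
$\det Q=\mu^3D^4$, so $Q$ and $\mu$ give $A^TA$, and the forms
$\omega_a+u_a\omega_0$ give the horizontal conformal class.

We use the time $\tau$ with $d\tau=D\,dt/\mu$ and denote $d/d\tau$ by a prime. A
complete non-compact Ricci-flat manifold has infinite volume, so
\begin{equation}\label{vol}
\int\mu^2|d\tau|=\int\mu|D|\,dt=\infty .
\end{equation}
Choose a matrix $\Xi$ with $\Xi^TQ\Xi=I$ and $\Xi'=-\frac12Q^{-1}Q'\Xi$, and put
\[
Z=2\mu\,\Xi^TP\Xi,\qquad \nu=\Xi^Tv,\qquad \Sigma=\tr Z-1 .
\]

{\bf Lemma 2.} {\it If $\Phi$ is parallel, then $Z$ is symmetric, $\det Z<0$, and
\begin{equation}\label{main}
\begin{gathered}
Z'=Z-Z^3+\Sigma\Big(Z+\frac12Z^2+\frac{Z\nu\nu^TZ}{2(1+|\nu|^2)}\Big),\\
\nu'=\tfrac12(\Sigma Z-Z^2)\nu,\qquad \mu'=(\Sigma+1)\mu .
\end{gathered}
\end{equation}
Moreover the matrix $\Gamma=4\mu^2\Xi^T\Xi$ satisfies
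\begin{equation}\label{frame}
\Gamma=Z^2-\frac{Z\nu\nu^TZ}{1+|\nu|^2},\qquad \Xi'=\tfrac12\Xi(\Sigma Z-\Gamma-Z^2).
\end{equation}}

{\bf Proof.} The form $d(\hat\eta_a\wedge\omega_b)$ is skew in $a,b$, and
$\hat\eta_a\wedge\omega_0$ is closed. One finds that $d\psi=0$ means $P=P^T$. Next,
$d\eta_{123}=\sum\hat\eta_c\wedge\omega_c$,
$d(\eta_a\wedge\omega_0)=-2\hat\eta_a\wedge\omega_0$, and
\[
d(\eta_a\wedge\omega_b)=\delta_{ab}\Big(2\sum\hat\eta_c\wedge\omega_c-8\eta_{4567}\Big)
-2\hat\eta_a\wedge\omega_b-2\hat\eta_b\wedge\omega_a .
\]
Since $Q^{-1}=\Xi\Xi^T$, we have $\tr Z=2\mu\tr Q^{-1}P$. So
$\partial_t\psi=d\varphi$ becomes
\begin{equation}\label{Pv}
\mu'=(\Sigma+1)\mu,\quad P'=-\mu\Sigma I+2\mu^2(Q^{-1}P+PQ^{-1}),\quad v'=2\mu^2Q^{-1}v .
\end{equation}
It follows that $Q'=-2\mu\Sigma P+4\mu^2(I+PQ^{-1}P)$, that is
$\Xi^TQ'\Xi=-\Sigma Z+\Gamma+Z^2$. The identity $P^2=Q+vv^T$ reads
$Z\Gamma^{-1}Z=I+\nu\nu^T$. These two relations give \eqref{frame}. Differentiating
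$Z$ and $\nu$ we get $Z'=(\Sigma+1)Z-\frac12\Sigma\Gamma+\Sigma Z^2-Z^3$ and the
stated equation for $\nu$. \hfill$\Box$

\medskip
By Rellich's theorem $Z$ has analytic eigenvalues $\zeta_i$ and an analytic
orthonormal eigenbasis. Let $\nu_i$ be the components of $\nu$ in this basis, and put
$c_i=\nu_i^2/(1+|\nu|^2)$, so that $c_1+c_2+c_3<1$. Then
\begin{equation}\label{eig}
(\log|\zeta_i|)'=1-\zeta_i^2+\Sigma\big(1+\tfrac12\zeta_i(1+c_i)\big).
\end{equation}
Suppose that at some moment $\nu$ is zero or an eigenvector of $Z$. By \eqref{main}
and \eqref{frame} this persists, the eigenbasis is constant, and the columns of
$\Xi$ in this basis have constant orthogonal directions. After a rotation $P$ and
$Q$ are diagonal and $v$ lies on the first axis. We call such a solution
{\it diagonal}. It is the structure of \cite{BM}, its metric is $(*)$, and
\begin{equation}\label{diagf}
\begin{gathered}
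\mu=\frac{B^2C^2}4,\qquad D=A_1A_2A_3,\qquad |\nu|=\frac{|B^2-C^2|}{2BC},\\
\operatorname{spec}Z=\Big\{-\frac{B^2+C^2}{2A_2A_3},\ -\frac{BC}{A_1A_3},\ -\frac{BC}{A_1A_2}\Big\}.
\end{gathered}
\end{equation}

The next lemma is all that we need to know about the singular orbit.

\medskip
{\bf Lemma 3.} {\it The following holds as $t\to0$.

(a) On $E_1$ and $\R^8$ we have $D>0$ and $(\zeta_1,\zeta_2,\zeta_3)\to(1,1,-1)$.

(b) On $\K_F$ and $\K_{\C P^3}$ we have $D>0$, the vector $\nu$ is bounded, $\zeta_2$
has a positive limit, $\zeta_1\sim-\zeta_3\to+\infty$, and the integral
$\int\zeta_1^2d\tau$ diverges at $t=0$.

(c) On $\cS$ we have $D<0$, $P<0$, $P\to0$, and $\mu$ has a positive limit.}

\medskip
{\bf Proof.} We have $PQ^{-1}P=L^TL$ and $\tr L^TL=3+|\nu|^2$. Splitting
$\sum x_a\omega_a$ into its self-dual and anti-self-dual parts gives
$4|Lx|^2=\mu|\sum x_a\omega_a|^2+2|x|^2$. Hence the $\zeta_i^2$ are the eigenvalues of
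the quadratic form
\[
\mu D^{-2}\Big(\mu\Big|\sum x_a\omega_a\Big|^2+2|x|^2\Big)
\quad\text{with respect to}\quad\Big|\sum x_a\eta_a\Big|^2 .
\]
So $\zeta_i^2$, $3+|\nu|^2$, $\mu$ and $|D|$ depend only on the metric. If the metric
changes by a factor $1+o(1)$, then so do they.

Up to such a factor, a smooth metric near $G/K$ is the sum of the flat metric of the
slice and an invariant metric on $G/K$. After a rotation this is a metric $(*)$ with
$(|A_1|,|A_2|,|A_3|,B,C)$ equal to
\[
(2t,a,a,\sqrt2a,\sqrt2t),\quad(t,t,t,t,t),\quad(4t,a,a,b,c),\quad(t,t,t,b,b)
\]
on $E_1$, on $\R^8$, on the line bundles and on $\cS$ respectively. We read off the
$|\zeta_i|$ from \eqref{diagf} and use $\det Z<0$ and $d\mu/dt=D\tr Z$.

In case (a), $\zeta_i^2\to1$, so $\tr Z$ tends to $1$ or $-3$. Since
$\mu\sim\int_0^t|D|\,dt$, the limit is $1$ and $D>0$.

In case (b), one eigenvalue has a non-zero limit, and the other two have modulus
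$\sim bc/(4at)$. The function $\mu$ is smooth and even in $t$, because the element of
$K$ which reverses the normal geodesic preserves the horizontal subspace. So $\tr Z$
is bounded and the two large eigenvalues have opposite signs. The third is then
positive. By \eqref{eig}, $\zeta_1'<0$ near $t=0$, hence $D>0$. Finally
$\zeta_1^2d\tau\sim dt/t$.

In case (c), $\nu=0$, $|\zeta_i|\sim R=b^2/t^2$ and $R^2|d\tau|\sim4\,dt/t$. If the
signs were $(+,+,-)$, then \eqref{eig} would give $(\log|\zeta_1/\zeta_3|)'\sim R^2$,
contradicting $|\zeta_1/\zeta_3|\to1$. So $Z<0$ and $(\log|\zeta_i|)'\sim R^2/2$,
whence $D<0$. The eigenvalues of $P$ are $2\mu/\zeta_i\to0$. \hfill$\Box$

\section{Solutions with an additional circle symmetry.}

Let $G=SU(3)$, and let $H^0\subset T^2$ have weights $k=(k_1,k_2,k_3)$, where
$\sum k_i=0$. Denote by $\mathfrak m_i$ the real root space of the two indices other
than $i$. The group $T^2$ acts on $M$ from the right. Let $\xi$ be the vector field
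generated by $\sqrt{-1}\,|k|^{-2}\diag(k_2-k_3,k_3-k_1,k_1-k_2)$.

If $M\ne N_{1,1}$, this action preserves $\Phi$. Indeed $\iota_\xi\psi$ is an
$H^0$-invariant $3$-form on $\bigoplus\mathfrak m_i$. The $T^2$-weights of such
$3$-forms are zero, roots and doubled roots, and no root vanishes on $H^0$. So
$\mathcal L_\xi\psi=d\iota_\xi\psi$ is $T^2$-invariant. As the flow of $\xi$ is
periodic, $\mathcal L_\xi\psi=0$, and $\psi$ determines $\varphi$ up to sign.

For a $T^2$-invariant structure the metric is $-\frac12a_i^2\tr(\cdot\,\cdot)$ on
$\mathfrak m_i$, and we put $f=\pm|\xi|$. The equations are \cite{KY1,R1,Chi1}
\begin{equation}\label{AW}
\frac{\dot a_i}{a_i}=\frac{a_1^2+a_2^2+a_3^2-2a_i^2}{a_1a_2a_3}+\frac{k_if}{a_i^2},
\qquad \frac{\dot f}{f}=-\sum_i\frac{k_if}{a_i^2}.
\end{equation}
They give $\frac d{dt}(a_1a_2a_3f)=f\sum a_i^2$. Since $a_1a_2a_3f$ vanishes at $t=0$,
we have $a_1a_2a_3>0$. Replacing $k$ by $-k$ if necessary, we take $a_i,f>0$. On $W$
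and $E_j$ we have, in a suitable numbering,
\begin{equation}\label{init}
a_1(0)=0,\qquad a_2(0)=a_3(0)>0,\qquad f(0)<\infty .
\end{equation}
The metrics $(*)$ on $\cS$ with $A_2=A_3$ and $B=C$ also satisfy \eqref{AW} and
\eqref{init}, with $k=\pm(-2,1,1)$, $a_1=|A_2|$, $a_2=a_3=B/\sqrt2$ and $f=|A_1|/2$.

\medskip
{\bf Lemma 4.} {\it Let $k\ne0$. Positive solutions of \eqref{AW}, \eqref{init} exist
only if $k_1\le0$. Up to scale they form a family $g_q$, where $q\in\R$ if $k_1<0$
and $q>0$ if $k_1=0$. There is a number $q_*$ in this range such that:

-- for $q<q_*$ the solution degenerates at a finite $t$;

-- for $q=q_*$ it is AC: $a_i/t$ and $f/t$ have positive limits as $t\to\infty$;

-- for $q>q_*$ it is ALC: $a_i/t\to1$ and $f$ has a positive limit.}

\medskip
{\bf Proof.} Put $S=\sum a_i^2$, $x_i=a_i^2/S$, $w=\sum x_i^2$,
$\lambda=2a_1a_2a_3f/S^2$ and $dT=S\,dt/(a_1a_2a_3)$. Then
\begin{equation}\label{xl}
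\frac{dx_i}{dT}=4x_i(w-x_i)+k_i\lambda,\quad \frac{d\lambda}{dT}=(8w-3)\lambda,\quad
\frac{dS}{dT}=(2-4w)S .
\end{equation}
In the variables $\chi_i=x_i/\sqrt\lambda$ and $d\sigma=\sqrt\lambda\,dT$ this becomes
\begin{equation}\label{chi}
\frac{d\chi_i}{d\sigma}=\chi_i\Big(\frac32\sum_j\chi_j-4\chi_i\Big)+k_i .
\end{equation}
In the positive octant the Jacobian of \eqref{chi} has positive off-diagonal
entries. Moreover \eqref{chi} is the gradient flow of
$\mathcal E=\frac34(\sum\chi_i)^2-2\sum\chi_i^2+\sum k_i\log\chi_i$ for the metric
$\sum d\chi_i^2/\chi_i$.

\smallskip
{\it Local solutions.} By \eqref{init}, $(x,\lambda)$ tends to the equilibrium
$O=(0,\frac12,\frac12;0)$ as $T\to-\infty$. For $\varrho=x_1/\lambda$ and
$\delta=x_2-x_3$ we have
\[
\frac{d\varrho}{dT}=(1-6x_1^2-2\delta^2)\varrho+k_1,\qquad
\frac{d\delta}{dT}=(-2+6x_1^2+2\delta^2)\delta+(k_2-k_3)\lambda .
\]
So $\varrho\to-k_1$, and $k_1\le0$. At the point $(\varrho,\delta,\lambda)=(-k_1,0,0)$
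the eigenvalues are $1,-2,1$. On the unstable surface the linear part is the
identity, so the flow there is analytically linearizable by Poincar\'e's theorem.
Hence its orbits with $\lambda>0$ are analytic curves
\begin{equation}\label{loc}
\varrho=-k_1+q\lambda+O(\lambda^2),\qquad \delta=\tfrac13(k_2-k_3)\lambda+O(\lambda^2),
\end{equation}
one for each $q\in\R$. Those with $x_1>0$ define $g_q$.

\smallskip
{\it Three types of solutions.} Follow a solution of \eqref{chi} forward while it
stays in the open octant.

Suppose it is unbounded (type 2). Then there is a sequence of moments at which
$\lambda\to0$ and $d\lambda/dT\le0$, that is $w\le3/8$. On the invariant set
$\lambda=0$ we have $dw/dT=8(w^2-\sum x_i^3)\le0$. For $w\le3/8$ equality holds only
at $x=(\frac13,\frac13,\frac13)$. This point is a sink of the $(x,\lambda)$-system,
with eigenvalues $-\frac43,-\frac43,-\frac13$. So its open basin contains all points
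with $\lambda=0$ and $w\le3/8$, and the solution converges to it exponentially.
Integrating \eqref{xl} gives the ALC asymptotics. Type 2 is an open condition.

Suppose it is bounded and reaches the boundary in finite time (type 0). Faces with
$k_i>0$ repel, and faces with $k_i=0$ are invariant. So some $\chi_i$ with $k_i<0$
changes sign. This is also an open condition, and it happens at a finite $t$.

Otherwise it is bounded and exists for all $\sigma$ (type 1). Its limit set is
invariant, so it misses the faces with $k_i\ne0$. On a face with $k_i=0$ the sum
$U=\sum\chi_j$ satisfies $dU/d\sigma\le-U^2/2$, and the origin is not an
equilibrium. So every orbit in that face leaves the closed octant, and the limit
set misses that face too. By the gradient property the limit set consists of
equilibria.

There is exactly one equilibrium $\chi^*$. Indeed, the conditions are $w=3/8$ and
$4x_i^2-\frac32x_i=k_i\lambda$. The first gives $x_i=\frac13+\frac16\cos\phi_i$ with
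$\phi_i=\phi+2\pi i/3$, and the second becomes
$36k_i\lambda=7\cos\phi_i+2\cos2\phi_i$. The argument of
$7e^{\sqrt{-1}\phi}+2e^{-2\sqrt{-1}\phi}$ increases strictly and makes one turn, so
$\phi$ and $\lambda>0$ are determined uniquely. Thus solutions of type 1 converge to
$\chi^*$ and are AC.

\smallskip
{\it Comparison.} Let $q<\tilde q$. Compare the point $\chi$ of the first orbit at
the value $\lambda$ with the point $\tilde\chi$ of the second at the value
$\lambda-c\lambda^3$. By \eqref{loc},
\[
\tilde\chi_1-\chi_1=(\tilde q-q+o(1))\lambda^{3/2},\qquad
\tilde\chi_i-\chi_i=\big(\tfrac c4+O(1)\big)\lambda^{3/2}\quad(i=2,3),
\]
where the bound $O(1)$ does not depend on $c$ once $\lambda$ is small. For large $c$
all three differences are positive. By Kamke's comparison theorem \cite{Smith} they
stay positive. Hence the type is a non-decreasing function of $q$.

At $\chi^*$ we have $(\operatorname{Hess}\mathcal E)\chi^*=-2(k_i/\chi_i^*)\ne0$, and
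this vector is orthogonal to $\chi^*$. So the Hessian is indefinite, and the largest
eigenvalue $\kappa$ of the Jacobian is positive. By the Perron--Frobenius theorem it
has a positive left eigenvector $l$. If both solutions converged to $\chi^*$, then
$l\cdot(\tilde\chi-\chi)>0$ would eventually grow at rate at least $\kappa/2$, which
is absurd. So at most one $q$ has type 1.

It remains to see that the open types 0 and 2 both occur. In the
$(x,\lambda)$-space the orbits \eqref{loc} fill one half of the unstable surface of
$O$. This half is bounded by two orbits in $\lambda=\delta=0$, on which
$dx_1/dT=2x_1(1-x_1)(1-3x_1)$. The one with $x_1>0$ tends to the sink, so its
neighbours have type 2. If $k_1<0$, the neighbours of the one with $x_1<0$ have
type 0. If $k_1=0$, the orbit $q=0$ lies in the face $\chi_1=0$ and leaves the octant,
so small $q>0$ have type 0. \hfill$\Box$

\medskip
We take $k=(-1,-j,j+1)$ for $E_j$, $k=(-2,1,1)$ for $\cS$ and $k=(0,-1,1)$ for $W$.
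On $W$ the opposite sign of $k$ only interchanges $a_2$ and $a_3$.

The metrics $g_q$ are smooth at $t=0$. For $SU(3)$ this is due to Reidegeld
\cite{R1}, and it can be read off from \eqref{loc}. If $k_1<0$, then $\lambda$ is an
analytic function of $t^2$. So $a_1$ and $f$ are odd, with $\dot a_1(0)=1$ and
$\dot f(0)=-1/k_1$, while $a_2^2+a_3^2$ and $(a_2^2-a_3^2)/t^2$ are even. On $\cS$ we
have $\delta\equiv0$. If $k_1=0$, then $\lambda$ is analytic in $t$, and the orbit is
preserved by $(\varrho,\delta,\lambda)\mapsto-(\varrho,\delta,\lambda)$. So $a_1$ and
$a_2^2-a_3^2$ are odd, $\dot a_1(0)=2$, and $f$ and $a_2^2+a_3^2$ are even. These are
the conditions for a smooth extension. The parallel form extends too, since the
singular orbit has codimension at least $3$.

This settles the classification on $W$ and on $E_j$ for $j\ne1$.

\section{Solutions with a $3$-Sasakian principal orbit.}

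First let $X$ be $E_1$, $\R^8$, $\K_F$ or $\K_{\C P^3}$. By Lemma 3, $\tau$ increases
with $t$ and $\zeta_1,\zeta_2>0>\zeta_3$. Put $\beta=-\zeta_3$ and
$p=\zeta_1+\zeta_2$, so that $\Sigma=p-\beta-1$.

\medskip
{\bf Lemma 5.} {\it One of the following holds:

(i) $\zeta_1\equiv\beta$ and $\zeta_2\equiv1$, so that $\Sigma\equiv0$;

(ii) $\Sigma>0$ and $\nu_1=\nu_2=0$ for all $t$, and $\zeta_1,\zeta_2\to\infty$ as
$t\to\infty$.}

\medskip
{\bf Proof.} By \eqref{eig},
\begin{equation}\label{beta}
(\log\beta)'=(1-\beta)p+\tfrac12\beta(1-c_3)\Sigma .
\end{equation}
This is negative for $\beta\ge2$, so $\beta$ is bounded as $t\to\infty$. Also
$(\log\mu)'=p-\beta<p$, so \eqref{vol} implies
\begin{equation}\label{div}
\int^{t=\infty}(1+p)\,d\tau=\infty .
\end{equation}
In particular $\tau\to\infty$ if $p$ is bounded.

\smallskip
{\it Step 1: the sign of $\Sigma$.} For $x=\log(\zeta_1/\beta)$ and $y=\log\zeta_2$,
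equation \eqref{eig} gives
\begin{equation}\label{xy}
\begin{aligned}
2x'&=-[\zeta_1(1-c_1)+\beta(1-c_3)](\zeta_1-\beta)+[\zeta_1(1+c_1)+\beta(1+c_3)](\zeta_2-1),\\
2y'&=[2+\zeta_2(1+c_2)](\zeta_1-\beta)-\zeta_2(1-c_2)(\zeta_2-1).
\end{aligned}
\end{equation}
Here $\zeta_1-\beta$ and $\zeta_2-1$ are positive multiples of $x$ and $y$. So
\eqref{xy} is a linear system with negative diagonal and positive off-diagonal
coefficients. Its zero solution is case (i), which we now exclude. If $xy\ge0$ at
some moment, then $xy>0$ afterwards. While $xy<0$, both $|x|$ and $|y|$ decrease.
By Lemma 3, $x\to0$ as $t\to0$, so $xy<0$ cannot hold on an initial interval. Thus
$x$, $y$ and $\Sigma=(\zeta_1-\beta)+(\zeta_2-1)$ have a common constant sign $\eps$.

\smallskip
{\it Step 2: the functions $\tilde x=\log(\zeta_2/\beta)$ and $\tilde y=\log\zeta_1$
eventually have the sign $\eps$ too.} They satisfy \eqref{xy} with the indices $1$ and
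$2$ interchanged. So the claim can only fail if $\tilde x\tilde y<0$ for all $t$. In
case (a) of Lemma 3 this is impossible, as in Step 1. In case (b) it means
$\tilde x<0<\tilde y$, and then
\[
\zeta_2<1<\zeta_1<\beta\quad(\eps=-1)\qquad\text{or}\qquad
1<\zeta_2<\beta<\zeta_1\quad(\eps=1).
\]
Moreover $\tilde x'\ge\frac12(\zeta_1-1)>0$ and $\tilde y'\le\zeta_2-\beta<0$. Hence
$p$ is bounded as $t\to\infty$, and $\tau\to\infty$. The monotone functions
$\tilde x,\tilde y$ must tend to zero, so $\zeta_1,\zeta_2,\beta\to1$. But near these
values \eqref{xy} expresses $(x+y)'$ as a combination of $\zeta_1-\beta$ and
$\zeta_2-1$ with positive coefficients. So $|x+y|$ eventually increases, although it
tends to zero. This contradiction proves the claim.

\smallskip
{\it Step 3: $\eps=1$ and $\zeta_1,\zeta_2\to\infty$.} Let $\zeta$ be
$\min(\zeta_1,\zeta_2)$ if $\eps=1$ and $\max(\zeta_1,\zeta_2)$ if $\eps=-1$. We
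consider only large $t$. By Step 2, $z=\eps\log(\zeta/\beta)$ and $\eps(\zeta-1)$ are
positive.

Suppose first that $\eps=-1$ and $\beta\ge1$ throughout. Then $\Sigma\le2\zeta-2$, and
\eqref{eig} gives $(\log\zeta)'\le\zeta-1$. So $\zeta\to0$ and $\mu$ decays
exponentially in $\tau$, contrary to \eqref{vol}.

By \eqref{beta}, $\eps\beta'>0$ whenever $\eps(\beta-1)\le0$. So in the remaining
cases $\eps(\beta-1)>0$ for large $t$; for $\eps=1$ we use here that $\beta$ starts
from $1$ or $\infty$. For $\{i,j\}=\{1,2\}$ equation \eqref{eig} gives
\[
\Big(\log\frac{\zeta_i}\beta\Big)'=\tfrac12(\zeta_i+\beta)(\beta-1+\zeta_j-\zeta_i)
+\tfrac12\Sigma(\zeta_ic_i+\beta c_3).
\]
Hence, almost everywhere,
\begin{equation}\label{z}
z'\ge\tfrac12(\zeta+\beta)\big(|\beta-1|+|\zeta_1-\zeta_2|\big)+\tfrac12\beta c_3|\Sigma| .
\end{equation}
The first term on the right is at least $\frac14|\beta-1|p$. Combining this with
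\eqref{beta} we obtain
\begin{equation}\label{zb}
(4z+\eps\log\beta)'\ge\tfrac12\beta|\Sigma| .
\end{equation}
We have $|\Sigma|\ge(1-e^{-z})p$ for $\eps=1$, and $|\Sigma|\ge1-e^{-z}$ for $\eps=-1$.
Since $z$ increases, in both cases $|\Sigma|\ge\kappa(1+p)$ for some $\kappa>0$.

Let $\eps=-1$. Then $\tau\to\infty$, and $\beta'\ge-\beta^2$ by \eqref{beta}. So
$\beta\ge1/(\tau+c)$ for some $c$, and $\int\beta\,d\tau=\infty$. If $z$ were bounded,
\eqref{zb} would give $\beta\to0$, and then \eqref{z} would give $z'\ge\beta/4$, a
contradiction. Thus $p/\beta\to0$, and eventually
$(\log\mu)'\le-\frac34\beta\le-\frac34(\tau+c)^{-1}$. This contradicts \eqref{vol}.

So $\eps=1$. As $\beta>1$ is bounded, \eqref{zb} and \eqref{div} give $z\to\infty$,
that is $\zeta_1,\zeta_2\to\infty$.

\smallskip
{\it Step 4: $N=\nu_1^2+\nu_2^2$ vanishes.} The eigenvalue $\zeta_3$ is simple.
Differentiating its eigenvector with the help of \eqref{main}, we find
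\begin{equation}\label{nu3}
(\nu_3^2)'=\beta\nu_3^2\Big(-\beta-\Sigma+\Sigma\sum_{i=1,2}\frac{\zeta_ic_i}{\zeta_i+\beta}\Big)
\le-\beta^2\nu_3^2 .
\end{equation}
Subtracting this from $(|\nu|^2)'=\sum\nu_i^2\zeta_i(\Sigma-\zeta_i)$ gives
\[
N'=\sum_{i=1,2}\nu_i^2\zeta_i\Big(\Sigma-\zeta_i-\frac{\Sigma\beta c_3}{\zeta_i+\beta}\Big)
\ge\sum_{\{i,j\}=\{1,2\}}\frac{\nu_i^2\zeta_i^2}{\zeta_i+\beta}(\zeta_j-2\beta-1).
\]
The equality shows that $N$ vanishes either identically or nowhere. Suppose $N>0$.
For large $t$ the inequality gives $N'\ge\frac12\zeta_1\zeta_2N\ge pN$, so
$N\to\infty$ by \eqref{div}. Since $\nu_3^2$ does not increase, $c_1+c_2\to1$. On the
other hand, by \eqref{eig} the positive function $U=1/\zeta_1+1/\zeta_2$ satisfies
\[
U'=-(\Sigma+1)U+\beta+1-\tfrac12\Sigma(c_1+c_2).
\]
So eventually $U'\le-p/4$, which contradicts \eqref{div}. \hfill$\Box$

\medskip
We can now list the metrics on each space.

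\medskip
{\bf Lemma 6.} {\it Up to homothety, the metric of $X$ is:

(a) on $\K_F$, one of the $\bar g_\alpha$ or one of the ALC-metrics of \cite{Baz1};
on $\K_{\C P^3}$, the Calabi metric or one of the ALC-metrics of \cite{Baz1};

(b) on $E_1$, one of the $g_q$, $q\ge q_*$, where $g_{q_*}=\bar g_1$; on $\R^8$, the
metric $\mathbb A_8$;

(c) on $\cS$, one of the $g_q$, $q\ge q_*$.}

\medskip
{\bf Proof.} (a) In case (i) of Lemma 5 the system is $Z'=Z-Z^3$,
$\nu'=-\frac12Z^2\nu$, $\mu'=\mu$. By Lemma 3(b), $\nu_1=\nu_3=0$, since otherwise
$\nu$ would be unbounded as $t\to0$. So the solution is diagonal, and
\[
\zeta_1^{-2}=1-C_1\mu^{-2},\qquad|\nu|^2=C_2\mu^{-1},\qquad C_1>0,\quad C_2\ge0 .
\]
By \eqref{diagf} these constants determine the metric. For $\bar g_\alpha$ they are
$C_1=(1-\alpha^4)^2/16$ and $C_2=\alpha^4/4$. The scale invariant ratio
$C_2/\sqrt{C_1}=\alpha^4/(1-\alpha^4)$ takes every non-negative value, so the metric
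is homothetic to some $\bar g_\alpha$. On $\K_{\C P^3}$ we have $C_2=0$, which is the
Calabi metric with holonomy $SU(4)$.

In case (ii), \eqref{nu3} and Lemma 3(b) give $\nu_3=0$ in the same way. So $\nu=0$,
and the solution is diagonal with $B=C$. Such solutions are classified in
\cite{Baz1}; see also \cite[Theorem 2]{BM}. The smooth complete ones on these two
bundles are the Calabi metric, for $|A_2(0)|=|A_3(0)|=B(0)$, and an ALC-metric for
each choice of $|A_2(0)|=|A_3(0)|<B(0)$.

(b) In case (i) we have $\zeta_1'=\zeta_1-\zeta_1^3$, and $\zeta_1\to1$ as $t\to0$.
So $Z$ is constant and $Z^2=I$. For $\hat\nu=Z\nu$, Lemma 2 gives
\[
\hat\nu=\frac{\hat\nu_0}{\sqrt\mu},\quad
\Gamma=I-\frac{\hat\nu\hat\nu^T}{1+|\hat\nu|^2},\quad
\Xi'=-\tfrac12\Xi(I+\Gamma),\quad u=2\mu\,\Xi\hat\nu
\]
with a constant vector $\hat\nu_0$. These formulas do not contain $Z$. So, up to a
rotation, $Q$ and $u$ are functions of $\mu$ which depend only on $|\hat\nu_0|$. If
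$\hat\nu_0=0$ the metric is the hyperk\"ahler cone, which on $\R^8$ is flat and so
excluded. Otherwise $|\hat\nu_0|$ is a scale factor. Since $\bar g_1$ is such a
solution, the metric is homothetic to $\bar g_1$.

In case (ii) the solution is diagonal with $c_1=c_2=0$, and
\[
(\zeta_1-\zeta_2)'=(\zeta_1-\zeta_2)\big(1-\zeta_1^2-\zeta_1\zeta_2-\zeta_2^2+\Sigma(1+p/2)\big).
\]
As $t\to0$, the last factor tends to $-2$ and $\zeta_1-\zeta_2\to0$. Hence
$\zeta_1\equiv\zeta_2$, and $\Phi$ is invariant under a circle of rotations.

On $E_1$ this circle preserves the collapsing directions, so it normalizes $K$ and
therefore lies in $K$. Thus Lemma 4 applies, and the metric is $g_q$ with $q\ge q_*$.
For the AC-metric $g_{q_*}$ the matrix $Z$ is bounded at infinity. So it belongs to
case (i) and equals $\bar g_1$.

On $\R^8$ we are left with a planar system for $(\zeta_1,\beta)$. Its linearization
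at $(1,1)$ is $\left(\begin{smallmatrix}1&-3/2\\1&-5/2\end{smallmatrix}\right)$, with
eigenvalues $\frac12$ and $-2$. Only one branch of the unstable curve has $\Sigma>0$.
The metric $\mathbb A_8$ is smooth, complete, non-flat and $Sp(2)$-invariant
\cite{CGLP1}, so it is this branch.

(c) Here $\nu=0$, so $P=-\diag(m_1,m_2,m_3)$ with $m_i>0$. In the variable
$s=\int_0^t\mu|D|\,dt$, which tends to infinity by \eqref{vol}, system \eqref{Pv} reads
\[
\frac{d\mu}{ds}=\sum_j\frac2{m_j},\qquad
\frac{dm_i}{ds}=\frac1\mu+\sum_j\frac2{m_j}-\frac4{m_i}.
\]
Thus $\frac d{ds}(m_i-m_j)=4(m_i-m_j)/(m_im_j)$, and we may assume
$m_1\ge m_2\ge m_3$. For $m=m_2+m_3$ we have $dm/ds=2/\mu+4/m_1$. Initially $m<2\mu$,
and this persists, because at $m=2\mu$ the derivative of $2\mu-m$ is at least
$12/m$. Therefore $m\,dm/ds\le12$ and $m^2\le24s$. If $m_2>m_3$, then
\[
\frac d{ds}\log\frac{m_2-m_3}{m}\ge\frac{16-12}{m^2}\ge\frac1{6s},
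\]
which contradicts $m_2-m_3<m$. So $m_2=m_3$, that is $A_2=A_3$, and Lemma 4 applies.
\hfill$\Box$

\medskip
{\bf Proof of Theorem 1.} The list follows from Lemmas 1, 4 and 6. Its members are
smooth and complete by \cite{BM,Baz1} and section 3. It remains to find the
holonomy; we treat $G=Sp(2)$ at the same time.

Suppose that the holonomy is not $Spin(7)$. As $X$ has no Euclidean factor, the
holonomy is $SU(4)$, $Sp(2)$ or $SU(2)^2$. So $X$ has non-zero parallel sections of
$\Lambda^2_7$. They form a space of dimension at most $3$ and hence are
$G$-invariant. Such a section restricts to each principal orbit as a closed form
$\iota_\xi\varphi$, where $\xi\ne0$ is an invariant vector field.

If $M$ is $N_{1,1}$ or $S^7$, then \eqref{forms} and $d\omega_a=2\,d\hat\eta_a$ show
that $\xi^T(I-2\mu Q^{-1}P)=0$. So $1$ is an eigenvalue of $Z$ for all $t$. This
fails on $\cS$ and in case (ii) of Lemma 5. For the other $M$, the form
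$\iota_\xi\varphi$ is a non-zero multiple of $\sum a_i^2\sigma_i$. Here $\sigma_i$ are
the area forms of $\mathfrak m_i$, oriented by the nearly K\"ahler structure of $F$.
This form is not closed, because $d\sigma_1=d\sigma_2=d\sigma_3\ne0$. Only case (i) of
Lemma 5 is left, and for $SU(3)$ it consists of the metrics $\bar g_\alpha$.
\hfill$\Box$

\section{Generalization to an arbitrary compact group.}

Now let the holonomy of $X$ be $Spin(7)$. Passing to a finite cover, we write $G$ as
the product of a torus and a simply connected semisimple group $G'$.

\medskip
{\bf Lemma 7.} {\it The group $G'$ is transitive on the principal orbits.}

\medskip
{\bf Proof.} The orbit $Y=G/K$ is simply connected, so $G'$ is transitive on it.
Suppose that $G'$ is not transitive on $G/H$. Then
$\mathfrak k'=\mathfrak k\cap\mathfrak g'$ is not transitive on $S^{n-1}$. Since
$\mathfrak k'\supset[\mathfrak k,\mathfrak k]$, this means that $n=2$ and
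$\mathfrak k'$ acts trivially on the normal plane.

The stabilizer of an oriented $2$-plane in $Spin(7)$ is $U(3)$, and it acts on that
plane through the determinant. Thus $Y$ carries an invariant almost Hermitian
structure $(J,\omega_Y)$ with $\Phi|_Y=\pm\frac12\omega_Y^2$, and
$\mathfrak k'\subset\mathfrak{su}(3)$. In particular $\omega_Y^2$ is closed.

Take a central element of $\mathfrak k$ which rotates the normal plane, and let
$\gamma$ be its component in $\mathfrak g'$. It acts on the tangent space
$\mathfrak g'/\mathfrak k'$ of $Y$ as $\operatorname{ad}\gamma$, with non-zero complex
trace. So $\gamma\notin\mathfrak k'$, while $\gamma$ commutes with $\mathfrak k'$.
Hence $\mathfrak k'$ fixes a vector and lies in the standard $\mathfrak{su}(2)$, and
$\dim G'$ is $6$, $7$ or $9$. No semisimple group has dimension $7$. The algebra
$\mathfrak{su}(2)^3$ does not contain the module $\C^2$ under any subalgebra
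$\mathfrak{su}(2)$. So $Y=G'=SU(2)\times SU(2)$.

The complex eigenvalues of $\operatorname{ad}\gamma$ are $0$, $\sqrt{-1}a$ and
$\sqrt{-1}b$, where $a+b\ne0$. Therefore $J$ is a multiple of
$\operatorname{ad}\gamma$ on each eigenspace of $(\operatorname{ad}\gamma)^2$ with
non-zero eigenvalue. Choose a factor $SU(2)$ in which $\gamma$ has a non-zero
component. Take a standard left-invariant co-frame $\theta_1,\theta_2,\theta_3$ of
this factor, with $\theta_3$ dual to that component. The plane spanned by
$\theta_1,\theta_2$ is rotated by $\operatorname{ad}\gamma$, so it is a complex line.
Hence $\theta_1\wedge\theta_2\wedge\omega_Y^2$ is a volume form on $Y$. But
$\theta_1\wedge\theta_2$ is a multiple of $d\theta_3$, so this volume form is exact,
which is impossible. \hfill$\Box$

\medskip
{\bf Proof of Theorem 2.} By Lemma 7 we may take $G$ semisimple. The space $M$
carries an invariant $G_2$-structure. By the classification in
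\cite[Theorem 1]{R2}, it is, up to covering, one of the following:

-- an Aloff--Wallach space, on which a subgroup $SU(3)$ of $G$ is transitive;

-- the sphere $S^7$, on which a subgroup $Sp(2)$ of $G$ is transitive;

-- the Berger space $SO(5)/SO(3)$;

-- one of $V^{5,2}$, $Q^{1,1,1}$, $M^{1,1,0}$, with $G$ locally $SO(5)$, $SU(2)^3$,
$SU(3)\times SU(2)$ respectively.

The first two cases give the stated list, by Theorem 1 and Lemmas 1 and 6. On $\cS$
the only AC-metric is $g_{q_*}$, so it is the Bryant--Salamon metric. The holonomy
of all these metrics was found in the proof of Theorem 1. The Berger space does not
occur, because its isotropy group is a maximal connected subgroup and it is not a
sphere.

In the last case $M$ is a circle bundle over a Hermitian symmetric space
$G/H_1$. The isotropy representation of $M$ is $\R\oplus\C^3$, and $H^0$ fixes no
vector of $\C^3$. The geodesic symmetry of $G/H_1$ is given by an element of $H_1$,
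which normalizes $H^0$. Right translation by this element acts on the invariant
tensors of $\R_+\times M$ as $+1$ on $\R^2$ and $-1$ on $\C^3$. So it is an isometry.
Write $\Phi=\frac12\Omega^2+\operatorname{Re}\Theta$ for an $SU(4)$-structure
$(\Omega,\Theta)$ adapted to this splitting. The isometry takes $\Phi$ to
$\frac12\Omega^2-\operatorname{Re}\Theta$, which is a second parallel $4$-form. Since a
Ricci-flat metric is analytic, the holonomy of $X$ cannot be $Spin(7)$.
\hfill$\Box$

\medskip
If $X$ has a finite fundamental group, both theorems apply to its universal cover.
We make no claim about Theorem 2 when the fundamental group is infinite. Lemma 4
holds for all $k$, so it also gives the exact range of complete metrics in the
orbifold families of \cite{Chi2}.

\end{document}
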